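\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\Large\textbf{\textsf{Random forests and sparsity: a sharp threshold for mtry}}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
At each node, Breiman's random forest looks for the best cut along $q=\texttt{mtry}$ coordinates drawn at random among $d$. We study how large $q$ must be for the forest to adapt to a regression function of $s$ variables. The trees use the empirical CART criterion and the bootstrap, with no sample splitting and no constraint on the cuts. We first prove that, along a whole branch, nearly all cuts in directions without signal fall close to an edge of the cell. This gives the order of the bandwidths of the forest kernel. We then show that, for regression functions with nonvanishing partial derivatives and a suitable node size, the mean absolute error reaches the $s$-dimensional minimax rate $n^{-1/(s+2)+o(1)}$ as soon as $(q-1)/(d-1)\geq 1-2^{-1/(s+2)}$. Among node sizes above the oracle one, this threshold is sharp up to one value of $q$. A slightly larger $q$ gives the minimax rate in mean squared error. The default $q=\lceil d/3\rceil$ is large enough for every $s\geq2$ when $d\geq18$.

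\medskip
\noindent\emph{Index Terms} --- Random forests, feature subsampling, sparsity, end-cut preference, rate of consistency, kernel methods.

\medskip
\noindent\emph{Mathematics Subject Classification}: 62G08, 62G20.
\end{abstract}

\section{Introduction}

The random forests of \citet{Br01} average CART trees \citep{BFOS84} grown on bootstrap samples. What separates them from bagging is that each node may only be cut along $q$ randomly chosen coordinates. The usual choice in regression is $q\approx d/3$ \citep{LW02}, a value supported by experience rather than by theory \citep{Sc18}.

A forest is a local averaging estimate, and its accuracy depends on the shape of its cells. \citet{Sc16} describes this shape by the connection function, the probability that two points share a leaf, and uses it as a kernel (KeRF). He computes this kernel for centred forests and obtains the rate $n^{-1/(3+d\ln 2)}$, up to logarithms. Breiman's forests are left out of that computation because their cells depend on the data. Yet this dependence is the reason for using them. If only $s$ variables matter, one hopes that the kernel is narrow in these $s$ directions and wide in the others, so that the rate is that of an $s$-dimensional problem.

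This hope has been examined in simplified models. \citet{Br04} and \citet{Bi12} obtain rates depending on $s$ for centred forests whose cuts concentrate on the relevant variables, but such forests are not minimax \citep{Kl21}. For the empirical CART criterion, consistency is known in additive models \citep{SBV15}, with a logarithmic rate \citep{KT24}. Under a sufficient impurity decrease condition, \citet{CVFL22} and \citet{MW23} obtain polynomial rates whose exponent depends on the constant in that condition. \citet{XCT26} reach minimax rates, up to logarithms, with a tree that examines all coordinates and is stopped before noise drives its cuts.

Feature subsampling raises two difficulties that such a tree avoids. First, a fixed proportion of the nodes may be offered irrelevant coordinates only, and these nodes are cut according to the noise. If such cuts were central, the minimax rate would be lost. It is known that a single cut on pure noise tends to fall near an edge \citep[Section 11.8]{BFOS84}; see also \citet{CKT22}. \citet{Is15} argues that this end-cut preference helps forests. Below the root, however, the noise in a cell has already been used to choose that cell, and the one-cut results no longer apply. Second, a relevant coordinate may not be offered for a long time, which leaves the cell too long in that direction. \citet{MFL24}, \citet{MFLL26} and \citet{SPS26} study the resulting competition between coordinates for population or midpoint versions of CART. The last of these papers takes as an assumption that cuts on noise variables fall exactly on an edge.

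We treat both difficulties for the empirical algorithm. We prove end-cut preference along entire branches, deduce the bandwidths of Breiman's kernel, and locate the value of $q$ from which the forest attains the $s$-dimensional minimax exponent. To our knowledge, this is the first proof that Breiman's forest attains this exponent with $q<d$, and the first sharp condition on \texttt{mtry} for a rate of consistency.

Section 2 sets the notation. End cuts and the kernel are the subject of Section 3, and rates of consistency that of Section 4. Section 5 gives numerical values and states the limits of the results. All proofs are in Section 6.

\section{Notations and first definitions}

\subsection{Notations}

We observe independent copies $(\X_1,Y_1),\dots,(\X_n,Y_n)$ of a pair $(\X,Y)\in[0,1]^d\times\mathbb R$, which is itself independent of the sample. The integers $s\le d$ and $q\le d$ are fixed, and $\log$ is the logarithm in base $2$. We use two assumptions.

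\medskip
\noindent\textbf{(H1)} \emph{$Y=m(\X)+\varepsilon$, where $\X$ is uniform on $[0,1]^d$ and $\varepsilon\sim\mathcal N(0,\sigma^2)$, $\sigma>0$, is independent of $\X$. The function $m$ is Lipschitz and depends only on $x_1,\dots,x_s$.}

\medskip
\noindent\textbf{(H2)} \emph{$s\geq2$, and $\partial_1m,\dots,\partial_sm$ are continuous and do not vanish on $[0,1]^d$.}

\medskip
The function $m$ need not be additive, and the algorithm is not told which coordinates are relevant. For a box $A$, we write $|A|$ for its volume, $v(A)=n|A|$ for its expected number of points, $\ell_j(A)$ for its $j$-th side length and $m_A$ for the Lebesgue average of $m$ over $A$.

\subsection{Breiman's forests and their kernel}

Each tree starts by drawing bootstrap multiplicities $w_1,\dots,w_n$. All our results also hold without resampling, that is with $w_i=1$. Let $N(A)=\sum_iw_i\1_{\X_i\in A}$, and let $\bar Y_A$ be the weighted mean of the responses in $A$. A cut of $A$ along coordinate $j$ is placed midway between two consecutive points of positive weight in $A$. It produces a lower part $A^-$ and an upper part $A^+$, and it decreases the residual sum of squares by its \emph{gain}
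\[
\Delta=\frac{N(A^-)N(A^+)}{N(A)}\,(\bar Y_{A^-}-\bar Y_{A^+})^2 .
\]
Let $G_j(A)$ be the largest gain along $j$.

Given a node size $k$, a cell with $N(A)\le k$, or with a single distinct point, is a leaf. For any other cell, a set of $q$ candidate coordinates is drawn uniformly, independently of everything else, and the best cut along these coordinates is performed. Ties go to the smallest index. Cuts are unconstrained, so a leaf may hold a single point.

Let $\Theta$ denote the weights and the candidate sets, and $A_n(\x,\Theta)$ the leaf containing $\x$. The tree predicts $m_n(\x,\Theta)=\bar Y_{A_n(\x,\Theta)}$. The forest $m_{M,n}$ averages $M$ independent trees, and $m_{\infty,n}(\x)=\E_\Theta[m_n(\x,\Theta)]$. Following \citet{Sc16}, the connection function and the KeRF estimate are
\[
K_n(\x,\z)=\P_\Theta[\z\in A_n(\x,\Theta)],\qquad
\widetilde m_{\infty,n}(\x)=\frac{\E_\Theta[N(A_n(\x,\Theta))\,m_n(\x,\Theta)]}{\E_\Theta[N(A_n(\x,\Theta))]} .
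\]
Without resampling, $\widetilde m_{\infty,n}$ is the kernel estimate with kernel $K_n$.

\section{End cuts and the shape of the kernel}

Call \emph{path} a sequence $[0,1]^d=A_0\supset\dots\supset A_T$ such that, for each $t<T$, $N(A_t)>k$ and $A_{t+1}$ is one of the two parts given by the best cut of $A_t$ along some coordinate $j_t$. Every branch of a tree is a path, whatever the candidate sets.

A coordinate $j$ is \emph{silent} in $A$ if $j>s$ or $v(A)\ell_j(A)^2\le1$. In the second case the variable is relevant, but its effect within $A$ is below the noise level. Step $t$ is silent if $j_t$ is silent in $A_t$. It is \emph{$\delta$-balanced} if both parts have volume at least $\delta|A_t|$.

\begin{theorem}\label{th:end}
Assume \textbf{(H1)} and let $k=n^\kappa$, $0<\kappa<1$. Fix $\delta,\eta,C_0>0$. With probability $1-O(n^{-4})$ over the sample and the weights, every path of length at most $C_0\log n$ has at most $\eta\log n$ steps that are both silent and $\delta$-balanced.
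\end{theorem}

The bound holds for all paths at once. We need this uniformity because the bias of a forest is governed by polynomially rare sequences of candidate sets. For typical sequences, it gives the bandwidths of the kernel.

\begin{theorem}\label{th:kernel}
Assume \textbf{(H1)} and \textbf{(H2)}. Let $k=n^\kappa$ with $2/(s+2)<\kappa<1$, and $h_n=(k/n)^{1/s}$. For every $q\geq1$ and every $a>0$, in probability,
\begin{gather*}
\inf\Big\{K_n(\X,\z):\ \max_{j\le s}|z_j-X_j|\le n^{-a}h_n,\ \max_{j>s}|z_j-X_j|\le n^{-a}\Big\}\to1,\\
\sup\Big\{K_n(\X,\z):\ \max_{j\le s}|z_j-X_j|\geq n^{a}h_n\Big\}\to0 .
\end{gather*}
\end{theorem}

Up to factors $n^{o(1)}$, the bandwidth is thus $h_n$ in the relevant directions and $1$ in the others. These are the bandwidths of a $k$-nearest neighbour rule that knows the relevant variables, in line with the interpretation of \citet{LJ06}. The value of $q$ does not appear here. It acts on the tails of the kernel, and through them on the bias.

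\section{Rates of consistency}

Throughout this section,
\[
k=n^{2/(s+2)+\rho}\quad\text{with}\quad0<\rho<\frac s{s+2},\qquad\text{and}\qquad\gamma(\mu)=1-2^{-\mu}.
\]

\begin{theorem}\label{th:upper}
Assume \textbf{(H1)} and \textbf{(H2)}.
\begin{itemize}
\item[$(i)$] If $q-1\geq\gamma\big(\frac1{s+2}\big)(d-1)$, then for all $1\le M\le\infty$,
\[
\E\,|m_{M,n}(\X)-m(\X)|\le n^{-\frac1{s+2}+\rho+o(1)} .
\]
\item[$(ii)$] If $q-1\geq\gamma\big(\frac s{(s-1)(s+2)}\big)(d-1)$, then for all $n^{2/(s+2)}\le M\le\infty$,
\[
\E\,[m_{M,n}(\X)-m(\X)]^2\le n^{-\frac2{s+2}+\rho+o(1)} .
\]
\end{itemize}
\end{theorem}

Letting $\rho$ tend to zero slowly gives $n^{-1/(s+2)+o(1)}$ and $n^{-2/(s+2)+o(1)}$. These are the minimax exponents for functions of $s$ variables with one bounded derivative \citep{St82}, and we call them optimal. The sign condition in \textbf{(H2)} does not improve them, since the small bumps of the minimax lower bound can be added to a linear function.

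\begin{corollary}\label{cor:kerf}
Under the assumptions of Theorem \ref{th:upper}$(i)$, for every $a>0$, we have $|\widetilde m_{\infty,n}(\X)-m(\X)|\le n^{-1/(s+2)+\rho+a}$ with probability tending to one.
\end{corollary}

For smaller $q$, the optimal exponent is lost, even in a linear model.

\begin{theorem}\label{th:lower}
Assume \textbf{(H1)} with $m(\x)=x_1+\dots+x_s$ and $s\geq2$. There is $a>0$, depending only on $s,d,q$, such that the following holds for every $\rho$ and all $n$ large enough.
\begin{itemize}
\item[$(i)$] If $q-1<\gamma\big(\frac1{s+2}\big)(d-s+1)$, then for all $1\le M\le\infty$,
\[
\E\,|m_{M,n}(\X)-m(\X)|\geq n^{-\frac1{s+2}+a}.
\]
\item[$(ii)$] If $q-1<\gamma\big(\frac2{s+2}\big)(d-s+1)$, then a single tree satisfies
\[
\E\,[m_{n}(\X,\Theta)-m(\X)]^2\geq n^{-\frac2{s+2}+a}.
\]
\end{itemize}
\end{theorem}

The bounds on $q$ in parts $(i)$ of the two theorems differ by $(s-2)\gamma(1/(s+2))<\ln2$. So at most one value of $q$ is undecided, and none is when $s=2$.

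\paragraph{The default value.} The condition of Theorem \ref{th:upper}$(ii)$ is strongest for $s=2$, where it reads $(q-1)/(d-1)\geq1-2^{-1/2}\approx0.293$. It holds for $q=\lceil d/3\rceil$ when $d\geq18$, and for $q=\lfloor d/3\rfloor$ when $d\geq33$. The default then gives the optimal exponent for all $s\geq2$ at once. This is so although, for $s=2$ and large $d$, about $4/9$ of the nodes are offered no relevant variable.

\paragraph{Dense models.} If $s=d$, then $q=1$ is polynomially suboptimal, while $q=2$ is optimal for both losses. This resembles the power of two choices in balanced allocations \citep{ABKU99}.

\paragraph{Forests and single trees.} For $s\geq3$ and large $d$, some values of $q$ satisfy the conditions of both Theorem \ref{th:upper}$(ii)$ and Theorem \ref{th:lower}$(ii)$. The forest then has the optimal exponent in mean squared error, and its trees do not.

\section{Numerical values and scope}

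The table gives the values of $q/d$ at which the conditions above take effect, for large $d$.

\begin{center}
\begin{tabular}{lcccc}
\hline
$s$ & $2$ & $3$ & $5$ & $10$\\
\hline
Forest, absolute error: threshold & $0.159$ & $0.129$ & $0.094$ & $0.056$\\
Forest, squared error: optimal above & $0.293$ & $0.188$ & $0.116$ & $0.062$\\
Tree, squared error: suboptimal below & $0.293$ & $0.242$ & $0.180$ & $0.109$\\
\hline
\end{tabular}
\end{center}

For example, take $d=100$ and $s=3$. The absolute error of the forest is optimal for $q\geq14$ and suboptimal for $q\le13$. Its squared error is optimal for $q\geq20$, while that of a single tree is suboptimal for $q\le24$.

The results have three main limits. The node size must grow polynomially: we say nothing about fully grown trees, and Theorem \ref{th:lower} does not cover $k\le n^{2/(s+2)+o(1)}$. For the squared error, the threshold is only shown to lie between the first two rows of the table. Finally, the dimension is fixed, the design is uniform, and \textbf{(H2)} makes $m$ monotone in each relevant variable. Theorem \ref{th:end} does not use this monotonicity.

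\section{Proofs}

We write $L=\log n$ and take $n$ large. Constants $c,C>0$ may change from line to line. In particular, $L^C$ stands for a fixed power of $L$. For $j\le s$, put
\[
u_j(A)=\log\big(v(A)\ell_j(A)^2\big).
\]
This quantity decreases along a path, so a silent coordinate stays silent.

\subsection{Preliminaries}

For a set $R$, let
\[
U(R)=\sum_iw_iY_i\1_{\X_i\in R}-n\int_Rm,\qquad V(R)=N(R)-n|R| .
\]
We prove Lemmas \ref{lem:unif} and \ref{lem:energy} and Theorem \ref{th:end} in the Poisson model. There the number of points is Poisson with mean $n$, and the weights are independent Poisson variables with mean one (or all equal one). Disjoint regions then carry independent data. Conditioning on an event of probability at least $c/n$ gives back our model, so failure probabilities $O(n^{-5})$ become $O(n^{-4})$.

We may replace $w_i$ by $w_i\1_{w_i\le L}$. This changes probabilities and means by less than any power of $n$, which we ignore. Bernstein's inequality then applies to $U$ and $V$, with variance at most $Cn|R|$ and scale parameter $CL$.

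The first lemma is a standard uniform bound \citep[compare][]{WW15,XCT26}.

\begin{lemma}\label{lem:unif}
With probability $1-O(n^{-5})$, all boxes $R$ satisfy $|U(R)|+|V(R)|\le L^4\sqrt{v(R)+1}$.
\end{lemma}

\begin{proof}
For boxes with corners in $n^{-2}\mathbb Z^d$, use Bernstein's inequality and a union bound. Any box differs from one of these by a subset of $2d$ grid slabs of width $n^{-2}$. With the required probability, each such slab has at most $L$ points, all with $w_i\le L$ and $|Y_i|\le L$.
\end{proof}

From now on, deterministic statements are made on this event. Since $N(R)(\bar Y_R-m_R)=U(R)-m_RV(R)$, every box with $N(R)\geq1$ satisfies
\begin{equation}\label{eq:basic}
\big|\sqrt{N(R)}-\sqrt{v(R)}\big|\le L^C,\qquad
|\bar Y_R-m_R|\le\frac{L^C}{\sqrt{N(R)}},\qquad
\frac1{N(R)}\le\frac{L^C}{v(R)} .
\end{equation}
In particular, $N(A)>k$ implies $v(A)\geq k/2$, and $N(A)\le k$ implies $v(A)\le2k$.

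\begin{lemma}\label{lem:signal}
Assume \textbf{(H2)} and let $N(A)>k$. Then $G_j(A)\le L^C$ for $j>s$, and for $j\le s$,
\[
c\,2^{u_j(A)/2}-L^C\le\sqrt{G_j(A)}\le C\,2^{u_j(A)/2}+L^C .
\]
If $G_j(A)\geq n^\zeta$ for a fixed $\zeta>0$, the relative position $r=|A^-|/|A|$ of the best cut along $j$ satisfies
\[
\delta_0\le r\le1-\delta_0,\qquad|r-1/2|\le\omega(\ell_j(A))+o(1).
\]
Here $\delta_0>0$ and $\omega$ depend only on $m$, and $\omega(0+)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, a cut at relative position $r$ has
\[
\sqrt\Delta=\sqrt{v(A)\,r(1-r)}\;|m_{A^+}-m_{A^-}|+O(L^C).
\]
Let $g(x_j)$ be the average of $m$ over the section of $A$ at $x_j$. Then $m_{A^+}-m_{A^-}$ is $\ell_j(A)/2$ times a weighted average of $g'$. For $j>s$, $g'=0$. For $j\le s$, $g'$ has constant sign, $c\le|g'|\le C$, and the oscillation of $g'$ tends to zero with $\ell_j(A)$, uniformly in $A$. Finally, by Lemma \ref{lem:unif}, some cut has $r=1/2+o(1)$. Comparing the best cut with this one gives all the claims.
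\end{proof}

\begin{lemma}\label{lem:opt}
Consider a best cut of $A$ along $j$. Let $y_0=(\bar Y_{A^-}+\bar Y_{A^+})/2$ and let $e$ be the sign of $\bar Y_{A^-}-\bar Y_{A^+}$. Let $R$ be a slab of $A^+$ adjacent to the cut, with $N(R)<N(A^+)$. Then $e\sum_{\X_i\in R}w_i(Y_i-y_0)\le0$. The reverse inequality holds for such slabs of $A^-$.
\end{lemma}

\begin{proof}
Move $R$ to the lower part and keep the two fitted values. The sum of squares changes by $-2(\bar Y_{A^-}-\bar Y_{A^+})\sum_{\X_i\in R}w_i(Y_i-y_0)$. Refitting can only lower it further, so this change is nonnegative. The other case is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{th:end}}

We show first that most silent balanced cuts have bounded gain. We then show that such cuts cannot follow each other closely many times. The reason is that a face created by a best cut is a local extremum of a random walk, and a later bounded gain forces the walk to be unusually flat beside this face. Among $p$ possible positions, the first event has probability about $1/p$, which offsets the choice of the position. The second event saves a further power of $p$.

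Put $Z(R)=(|U(R)|+|V(R)|)/\sqrt{v(R)}$.

\begin{lemma}\label{lem:energy}
With probability $1-O(n^{-5})$, we have $\sum_tZ(R_t)\le CL$ for all boxes $R_1\supset\dots\supset R_T$ with $|R_{t+1}|\le|R_t|/2$ and $v(R_T)\geq n^{\kappa/2}$.
\end{lemma}

\begin{proof}
Note that $T\le L$. Define $R^{(i)}\supset R$ as follows: if a side of $R$ has length in $(2^{-a-1},2^{-a}]$, round its endpoints outwards to multiples of $2^{-a-i}$. Then $R^{(i+1)}\subset R^{(i)}$ and $|R^{(i)}\setminus R|\le C2^{-i}|R|$. Let $D_t^0=R_t^{(0)}$ and $D_t^i=R_t^{(i-1)}\setminus R_t^{(i)}$ for $i\geq1$.

There are at most $2^{C(i+1)L}$ sequences $(R_t^{(0)},\dots,R_t^{(i)})_{t\le T}$. Indeed, in each coordinate the exponents $a_t$ are nondecreasing and at most $L$, which leaves $2^{CL}$ choices. Given them, a side of $R^{(0)}_{t+1}$ has at most $4\cdot2^{a_{t+1}-a_t}$ positions in the side of $R_t^{(0)}$. Each further refinement has at most $C^T$ choices.

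Fix such a sequence and signs, and let $f=\sum_t\pm\1_{D^i_t}/\sqrt{v(R_t^{(0)})}$. Then $\|f\|_\infty\le Ln^{-\kappa/4}$ and
\[
n\int f^2\le C2^{-i}\sum_{t,t'}2^{-|t-t'|/2}\le C2^{-i}L .
\]
Let $i_0=\lceil10\log L\rceil$. By Bernstein's inequality and a union bound, with the required probability,
\[
\sum_t\frac{|U(D_t^i)|+|V(D_t^i)|}{\sqrt{v(R_t)}}\le CL\sqrt{(i+1)2^{-i}}+1
\]
for all sequences and all $i\le i_0$. Sum over $i$. The remaining set $R_t^{(i_0)}\setminus R_t$ is a union of $2d$ boxes of volume at most $CL^{-10}|R_t|$. By Lemma \ref{lem:unif}, it contributes $O(1/L)$ to $Z(R_t)$.
\end{proof}

The next bound is classical. We include the version we need.

\begin{lemma}\label{lem:persist}
Let $\xi_1,\dots,\xi_p$ be independent and centred, with variances at least $c_0>0$ and partial sums $S_i$. Let $\xi^*=\max_i|\xi_i|$. For $x\geq0$,
\[
\P\big[\max_{i\le p}S_i\le x\big]\le(1+7/c_0)\,(x+\|\xi^*\|_2)/\sqrt p .
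\]
\end{lemma}

\begin{proof}
We may assume that $y=x+\|\xi^*\|_2\le\sqrt p$. Let $\tau$ be the exit time of $[-\sqrt p,x]$, capped at $p$. Then $\E S_\tau^-=\E S_\tau^+\le y$, so $\P[S_\tau<-\sqrt p]\le y/\sqrt p$. Moreover $S_\tau^2\le(x+\xi^*)^2+2\sqrt p\,S_\tau^-+4(\xi^*)^2$, whence $c_0\E\tau\le\E S_\tau^2\le7y\sqrt p$. The event of the lemma implies $S_\tau<-\sqrt p$ or $\tau=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:end}]
Constants $b$, $W$, $K$, $J$ are chosen below, in this order. Suppose that the events of Lemmas \ref{lem:unif} and \ref{lem:energy} hold, and that some path has more than $\eta L$ silent $\delta$-balanced steps.

\medskip
\emph{Step 1: many of these steps have bounded gain.} At such a step, silence gives $|m_{A_{t+1}}-m_{A_t}|\le Cv(A_t)^{-1/2}$. Therefore
\[
\sqrt\Delta\le C_\delta\sqrt{v(A_t)}\,|\bar Y_{A_{t+1}}-\bar Y_{A_t}|\le C_\delta\big(Z(A_t)+Z(A_{t+1})+1\big).
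\]
From one such step to the next, volumes shrink by a factor $1-\delta$ or less. The cells involved thus form a bounded number of chains as in Lemma \ref{lem:energy}, and the sum of $\sqrt\Delta$ over these steps is $O(L)$.

Choose $b\geq1$ so large that at most $\eta L/2$ of them have $\Delta>b^2$. At least $\eta L/(2d)$ of the others cut the same coordinate $j$. Call these steps \emph{marked}. Call two consecutive marked steps $t<t'$ a \emph{short pair} if $t'-t\le W$ and $|A_{t'}|\geq2^{-W}|A_t|$. At most $(C_0+1)L/W$ consecutive pairs are not short. For $W$ large, there are therefore at least $\eta L/(4d)$ short pairs.

\medskip
\emph{Step 2: selecting $J$ pairs at a common scale.} Let $H_l=H_0^{K^l}$, where $H_0$ is the largest power of two such that $H_{W+1}\le n^{\kappa/4}$. Thus $H_0\geq n^c$ for some $c>0$.

Take a short pair. The cut at step $t$ creates a face of $A_{t+1}$, say the lower one in direction $j$. Steps $t,\dots,t'-1$ move the lower face at most $W$ times. Measure these displacements in units of $\ell_j(A_t)$. One of the $W+1$ intervals $[H_{l+1}^{-1},H_l^{-1})$, $0\le l\le W$, contains none of them. Put $H=H_l$. Let $t_1\in[t,t')$ be the last step with displacement at least $1/H$, which exists because step $t$ qualifies. Let $\hat\chi$ be the position of the cut at step $t_1$. The lower face of $A_{t'}$ is within $WH^{-K}\ell_j(A_t)$ of $\hat\chi$.

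A fraction at least $1/(2W+2)$ of the short pairs have the same $l$ and the same orientation. By symmetry we treat lower faces only. Group these pairs according to $\lfloor D^{-1}\log(1/|A_t|)\rfloor$. There are at most $L/D+1$ groups, so for a large constant $D$ one of them contains $J$ pairs.

Round the first cell of these $J$ pairs outwards to a box $A^\circ$ with corners in $n^{-2}\mathbb Z^d$. Put $\ell=\ell_j(A^\circ)$ and $v=v(A^\circ)\geq k/2$. All cells $A_t,\dots,A_{t'}$ of the $J$ pairs lie in $A^\circ$. They occupy at least a fraction $c_1>0$ of its volume, hence of each of its sides, where $c_1$ depends on $J$ but not on $n$. Each pair begins with a balanced move of the lower face, so the $J$ positions $\hat\chi$ are at least $\delta c_1\ell$ apart.

\medskip
\emph{Step 3: each pair yields a witness.} Let $h=\ell H^{-K}$ and $\nu(x)=vx/\ell$, so that $\nu(h)\geq n^{\kappa/2}$. A \emph{witness} in $A^\circ$ consists of:
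\begin{itemize}
\item a position $\chi\in h\mathbb Z$ whose \emph{zone} $[\chi-\ell H^{-2},\chi+\ell H^{-2}]$ lies in the $j$-th side of $A^\circ$;
\item two boxes $B,B'$ in the section of $A^\circ$ orthogonal to $j$, of relative volume at least $c_1/2$, with corners on the grid that divides each side into $H$ equal parts;
\item two numbers $y,y'\in H^{-1}\mathbb Z$ bounded by $\|m\|_\infty+1$, and a sign $e$.
\end{itemize}
There are at most $H^{K+4d}$ witnesses. For an interval $I$ of the $j$-th axis, put
\[
\Xi(I)=U(I\times B)-yV(I\times B),\qquad\Xi'(I)=U(I\times B')-y'V(I\times B').
\]
Let $x_i=hH^i$, $I_i=(\chi+2^ihH,\chi+2^{i+1}hH]$ and $i_*=(K-3)\log H$. The witness \emph{occurs} if the following three events hold, for a suitable fixed $C$:
\begin{align*}
P^+&:\quad e\,\Xi\big((\chi+x_i,\chi+ax_i]\big)\le L^C\sqrt{\nu(x_i)}&&(0\le i\le K-3,\ a=2,\dots,H),\\
P^-&:\quad -e\,\Xi\big((\chi-ax_i,\chi-x_i]\big)\le L^C\sqrt{\nu(x_i)}&&(0\le i\le K-3,\ a=2,\dots,H),\\
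F&:\quad e\,\Xi'(I_i)\geq-5b\sqrt{v(I_i\times B')}&&(0\le i<i_*).
\end{align*}
They depend only on the data whose $j$-th coordinate lies in the zone.

Consider one of the $J$ pairs. Take $y_0$ and $e$ from Lemma \ref{lem:opt} at step $t_1$. Obtain $\chi$ by rounding $\hat\chi$, then $B,B'$ by rounding the sections of $A_{t_1},A_{t'}$, and $y,y'$ by rounding $y_0,\bar Y_{A_{t'}}$. We check that this witness occurs.

Let $R$ be the slab of $A_{t_1}$ just above $\hat\chi$, of width $x\in[h,\ell H^{-2}]$. Then
\[
\sum_{\X_i\in R}w_i(Y_i-y_0)=U(R)-y_0V(R)+v(R)(m_R-y_0).
\]
Both parts at step $t_1$ have at least $cv/H$ expected points. Hence \eqref{eq:basic} and silence give $|m_R-y_0|\le L^C\sqrt{H/v}$, and the last term is at most $L^C\sqrt{\nu(x)/H}$ in absolute value. Lemma \ref{lem:unif} bounds the effect of the three roundings. We get
\begin{equation}\label{eq:approx}
\sum_{\X_i\in R}w_i(Y_i-y_0)=\Xi\big((\chi,\chi+x]\big)+O\Big(L^C\sqrt{\nu(h)}+L^C\sqrt{\nu(x)/H}\Big).
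\end{equation}
For $x=ax_i$, the error is $O(L^C\sqrt{\nu(x_i)})$. So is $\Xi((\chi,\chi+x_i])$, by Lemma \ref{lem:unif}. Lemma \ref{lem:opt} now gives $P^+$, and the slabs below $\hat\chi$ give $P^-$.

In the same way, \eqref{eq:approx} holds for the slabs $R$ at the lower face of $A_{t'}$, with $\bar Y_{A_{t'}}$ and $\Xi'$ in place of $y_0$ and $\Xi$. Cutting off $R$ has gain at least $(\sum_{\X_i\in R}w_i(Y_i-\bar Y_{A_{t'}}))^2/N(R)$, and at most $b^2$ because $t'$ is marked. For $x\geq hH$, the error in \eqref{eq:approx} is $o(\sqrt{\nu(x)})$. Thus
\[
|\Xi'((\chi,\chi+x])|\le2b\sqrt{v((\chi,\chi+x]\times B')}.
\]
Taking differences gives $F$, since $2(1+\sqrt2)<5$. So $J$ witnesses with disjoint zones occur in $A^\circ$.

\medskip
\emph{Step 4: probability that a fixed witness occurs.} The conditions in $P^\pm$ for different $i$ involve disjoint regions. Each concerns $H-1$ independent centred increments. After division by $\sqrt{\nu(x_i)}$, these have variances bounded below, and $\|\xi^*\|_2\le L^C$ by Bernstein's inequality. Lemma \ref{lem:persist} gives
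\[
\P[P^\pm]\le L^CH^{-(K-2)/2}.
\]

Let $\mathcal G$ be generated by the positions and the weights, and put $v_i=v(I_i\times B')$. Call $i$ \emph{regular} if $N(I_i\times B')\geq v_i/2$ and $|\E[\Xi'(I_i)\mid\mathcal G]|\le b'\sqrt{v_i}$. By Chebyshev's inequality, there is $b'$, depending only on $\|m\|_\infty$, such that each $i$ is irregular with probability at most $2^{-6}$. By independence, more than half of the indices are irregular with probability at most $2^{i_*}2^{-3i_*}=2^{-2i_*}$.

Given $\mathcal G$, the $\Xi'(I_i)$ are independent Gaussian variables, with variance at least $\sigma^2v_i/2$ if $i$ is regular. The condition in $F$ at a regular index therefore has conditional probability at most
\[
\P\big[\mathcal N(0,1)\geq-\sqrt2(5b+b')/\sigma\big]=:2^{-2\lambda}.
\]
The constant $\lambda>0$ does not depend on $K$ or $J$.

Given $\mathcal G$, the event $P^+$ is decreasing and the event $F$ is increasing in the independent variables $e\varepsilon_i$. By the inequality of \citet{Ha60}, a decreasing event and an increasing event are negatively correlated under a product measure. Hence $\P[P^+\cap F]\le2^{-\lambda i_*}\P[P^+]+2^{-2i_*}$. Finally, $P^-$ is independent of $P^+\cap F$. The sum over all witnesses of the probability of occurring is thus at most
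\[
H^{K+4d}\Big(L^CH^{-(K-2)-\lambda(K-3)}+H^{-2(K-3)}\Big)\le\frac1H ,
\]
once we choose $K\geq4d+8$ with $\lambda(K-3)\geq4d+4$.

\medskip
\emph{Step 5: conclusion.} Witnesses with disjoint zones occur independently. So $J$ of them occur in a given $A^\circ$ with probability at most $H_0^{-J}$. There are $O(n^{4d})$ choices of $A^\circ$, $j$, $l$ and the orientation. It remains to choose $J$ such that $H_0^{-J}\le n^{-4d-5}$.
\end{proof}

\subsection{The branch of a test point}\label{sec:branch}

Assume \textbf{(H1)} and \textbf{(H2)}, with $\kappa=2/(s+2)+\rho$. Fix a small $\eta>0$. Choose $\delta<1/2$ with $\delta^\eta\le\eta$, and put $\zeta=\min(\eta\delta,\rho/8)$. The constants implied in $O(\eta)$ do not depend on $\eta$.

Let $\mathcal E$ be the event on which Lemma \ref{lem:unif} and Theorem \ref{th:end} hold, with $C_0$ chosen below. Since $|m_n-m|\le2\|m\|_\infty+\max_i|\varepsilon_i|$, its complement contributes $O(1/n)$ to all our risks. In this subsection we condition on a sample and weights in $\mathcal E$.

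Let $A_0,\dots,A_T$ be the branch of $\X$. The candidate sets met along it form an i.i.d.\ sequence independent of $\X$. A coordinate $j$ is \emph{active} in $A_t$ if $G_j(A_t)\geq n^\zeta$. By Lemma \ref{lem:signal}, an active coordinate is relevant and has $\log G_j=u_j+O(1)$. An inactive relevant coordinate has $u_j\le\zeta L+O(1)$. A step is a \emph{signal step} if it cuts an active coordinate, and a \emph{noise step} otherwise. It is a signal step exactly when some candidate is active.

\paragraph{Depth and estimation error.} For $t<T$,
\[
\sum_{j\le s}u_j(A_t)\geq(s+2)\log v(A_t)-2L\geq(s+2)(\rho L-1),
\]
so some coordinate is active. Each step is thus a signal step with conditional probability at least $q/d$. A signal step multiplies the volume by at most $1-\delta_0$, so there are at most $CL$ of them. Hence $\E T\le CL$, and $\P[T>C_0L]\le1/n$ for some $C_0$ that does not depend on $\eta$. Since a tree has at most $n$ leaves, the event
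\[
\mathcal S=\{T\le C_0L,\ |A_T|\geq n^{-2}\}
\]
has probability $1-O(1/n)$.

Internal nodes have volume at least $k/(2n)$. Their expected number is therefore at most $(2n/k)\,\E T$. Also, $\E[1/v(A_T)]$ is the expected number of leaves divided by $n$. By \eqref{eq:basic},
\begin{equation}\label{eq:var}
\E[1/N(A_T)]+\E(\bar Y_{A_T}-m_{A_T})^2\le L^C/k .
\end{equation}

\paragraph{Side lengths.} At a given time, let $\alpha_j$ be the number of past signal steps along $j$, and let $|\alpha|=\sum_{j\le s}\alpha_j$. Let $\vartheta$ be the sum of $\log(|A_t|/|A_{t+1}|)$ over the past noise steps. Since $\ell_j\le(1-\delta_0)^{\alpha_j}$, Lemma \ref{lem:signal} gives, uniformly,
\begin{equation}\label{eq:sides}
\log v=L-|\alpha|-\vartheta+o(L),\qquad\log\ell_j\le-\alpha_j+o(L)\quad(j\le s).
\end{equation}
The second relation is an equality up to and including the first time $j$ is inactive. It is also an equality whenever $j$ is active again later, because $u_j$ can then have dropped only by $O(1)$ in between.

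\begin{lemma}\label{lem:thin}
$\E[2^\vartheta\1_{\mathcal S}]\le n^{O(\eta)}$, where $\vartheta$ is taken at time $T$. This holds for any law of the candidate sets.
\end{lemma}

\begin{proof}
Let $B$ count the $\delta$-balanced noise steps. On $\mathcal S$, at most $\eta L$ of them are silent. Any other one cuts a coordinate with $0<u_j\le\zeta L+O(1)$ and lowers $u_j$ by at least $\delta$. Hence $B=O(\eta)L$.

Given the past and the candidate set, $\X$ is uniform in the cell. A noise step at relative position $r$ thus multiplies $2^{(1-\eta)\vartheta}$ on average by $r^\eta+(1-r)^\eta$. This is at most $2$, and at most $1+\eta$ if the step is not $\delta$-balanced. So $2^{(1-\eta)\vartheta-B}(1+\eta)^{-t}$ is a supermartingale. To conclude, note that $\vartheta\le2L$ on $\mathcal S$.
\end{proof}

\begin{lemma}\label{lem:balance}
Let $i,j\le s$, and suppose that the law of the candidate sets is invariant under the exchange of $i$ and $j$. With probability tending to one, $|\alpha_i-\alpha_j|\le2\zeta L$ during the first $C_0L$ steps, up to and including the first time $i$ or $j$ is inactive.
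\end{lemma}

\begin{proof}
If both are active and $\alpha_i\geq\alpha_j+\zeta L$, then $G_j>G_i$. A candidate set that selects $i$ then misses $j$, and replacing $i$ by $j$ in it gives a set that selects $j$. So $\alpha_i-\alpha_j$ has nonpositive drift above $\zeta L$. Apply Azuma's inequality, with a union bound over the start and the end of an excursion. Then exchange $i$ and $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kernel}]
With probability tending to one, $\vartheta=O(\eta)L$ and the conclusion of Lemma \ref{lem:balance} holds for all pairs. Suppose that some relevant coordinate becomes inactive before the leaf. At the first such time, \eqref{eq:sides} gives, for all $j\le s$,
\[
u_j\geq\big((s+2)\log v-2L\big)/s-4\zeta L-o(L)\geq2\zeta L,
\]
a contradiction. So all noise steps cut irrelevant coordinates.

At the leaf, $\log v=\kappa L+O(\eta)L$. By \eqref{eq:sides}, $\ell_j=h_nn^{O(\eta)}$ for $j\le s$, and $\ell_j\geq2^{-\vartheta}=n^{-O(\eta)}$ for $j>s$. Since $\X$ is uniform in its leaf, its distance to the faces in direction $j$ exceeds $n^{-\eta}\ell_j$ with probability tending to one. Take $\eta$ small compared with $a$ and apply Markov's inequality to the $\Theta$-probability of the exceptional event.
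\end{proof}

\subsection{Proof of Theorem \ref{th:upper}}

The counts $\alpha_j$ behave like a balanced allocation, as \citet{MFLL26} observe for midpoint trees. Exponential potentials are a standard tool for such processes \citep{PTW15}. To obtain the exact threshold, the potential must also reflect that a coordinate stops using up volume once it reaches the noise level.

Let $\beta\in[0,1]$ and
\[
\mu=\frac1{s+2\beta},\qquad\theta=\frac{1+\beta(s+1)}{s+2\beta},\qquad z=2^{-\mu}.
\]
For part $(i)$ we take $\beta=1$, so that $\mu=1/(s+2)$ and $\theta=1$. For part $(ii)$ we take $\beta=(s-2)/(2s)$, so that $\mu=s/((s-1)(s+2))$ and $\theta=1/2$. In both cases the assumption reads $1-(q-1)/(d-1)\le z$.

Let $\varphi$ be the even function with $\varphi(0)=0$ and $\varphi'(x)=\min(x/(\zeta L),1)$ for $x\geq0$. Define a process $\Psi$, started at $1$ and unchanged at noise steps. A signal step along $i$ multiplies it by
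\[
z^{\sum_{j\text{ active}}\varphi'(\alpha_j-\alpha_i)} ,
\]
where all quantities are taken just before the step. We show that $\Psi$ has small mean, and then that it controls the longest relevant side.

\begin{lemma}\label{lem:tournament}
Let $p_1,\dots,p_r\geq0$ satisfy $p_{i+1}\le zp_i$. Let $(g_{ij})$ be antisymmetric, with $0\le g_{ij}\le1$ for $i<j$. Then $\sum_ip_iz^{\sum_jg_{ij}}\le\sum_ip_i$.
\end{lemma}

\begin{proof}
Since $p_iz^{-i}$ is nonincreasing, $p$ is a nonnegative combination of the vectors $(z^{i-1}\1_{i\le r'})_i$. For such a vector, deleting the terms $j>r'$ increases the left-hand side. So we may assume $p_i=z^{i-1}$.

Consider a tournament in which, for $i<j$, player $i$ beats $j$ with probability $g_{ij}$. The expected score of $i$ is $i-1+\sum_jg_{ij}$. Any $l$ players have total score at least $\binom l2$, with equality for $l=r$ \citep[the condition of][]{La53}. The expected scores are therefore majorized by $(0,1,\dots,r-1)$. The claim follows from the convexity of $x\mapsto z^x$.
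\end{proof}

\begin{lemma}\label{lem:psi}
At time $T$, $\E[\Psi\1_{\mathcal S}\mid\X]\le n^{O(\eta)}$ and $\E[\Psi2^\vartheta\1_{\mathcal S}]\le n^{O(\eta)}$.
\end{lemma}

\begin{proof}
Number the active coordinates by decreasing gain. The $i$-th one is cut with probability
\begin{equation}\label{eq:pi}
p_i=\binom{d-i}{q-1}\Big/\binom dq,\qquad\text{and}\qquad p_{i+1}=\Big(1-\frac{q-1}{d-i}\Big)p_i .
\end{equation}
Thus $p_{i+1}\le zp_i$. For $i<j$ we have $u_i\geq u_j-O(1)$, hence $\alpha_i\le\alpha_j+o(L)$ and $\varphi'(\alpha_j-\alpha_i)\geq-o(1)$. By Lemma \ref{lem:tournament}, given that the step is a signal step, $\Psi$ is multiplied on average by at most $1+o(1)$.

This holds for any fixed value of $\X$, which proves the first bound. Since $\vartheta$ and $B$ change only at noise steps, $\Psi2^{(1-\eta)\vartheta-B}(1+\eta)^{-t}$ is a supermartingale. The second bound follows as in Lemma \ref{lem:thin}.
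\end{proof}

\begin{lemma}\label{lem:path}
At time $T$, $\max_{j\le s}\ell_j\le n^{-\frac1{s+2}+\theta\rho+O(\eta)}\,\Psi\,2^{\theta\vartheta}$.
\end{lemma}

\begin{proof}
Consider the potential
\[
\Phi=\sum_{j\le s}\big(|\alpha|+2\alpha_j-L\big)^++\sum_{i<j\le s}\varphi(\alpha_i-\alpha_j),
\]
which starts at zero and changes only at signal steps.

Take a signal step along a coordinate $i$ with $u_i\geq4\zeta L$. The second sum changes by $\sum_{j\le s}\varphi'(\alpha_i-\alpha_j)+o(1)$. We examine the two kinds of coordinates $j\le s$.
\begin{itemize}
\item If $j$ is active, then $L-|\alpha|-2\alpha_j\geq u_j-o(L)\geq3$ by \eqref{eq:sides}. Its term in the first sum stays zero.
\item If $j$ is inactive, then $\log v-2\alpha_j\le\zeta L+o(L)$. Indeed, this held when $j$ was first inactive, and the left-hand side decreases. Since $\log v-2\alpha_i=u_i+o(L)$, we get $\alpha_j-\alpha_i\geq\zeta L$, that is $\varphi'(\alpha_i-\alpha_j)=-1$. This offsets the increase of its term in the first sum, which is at most $1$.
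\end{itemize}
So $\mu\Phi$ increases by at most the increment of $\log\Psi$, plus $o(1)$.

The other signal steps have $\zeta L-O(1)\le u_i<4\zeta L$, and each lowers $u_i$ by at least a constant. There are $O(\zeta L)$ of them, and each changes $\Phi$ and $\log\Psi$ by $O(1)$. At time $T$ we therefore have
\begin{equation}\label{eq:phi}
\mu\Phi\le\log\Psi+O(\eta)L .
\end{equation}

Put $x_j=\alpha_j-L/(s+2)$ and $D=-\sum_{j\le s}x_j$. Then $|\alpha|+2\alpha_j-L=2x_j-D$. As $v(A_T)\le2k$, \eqref{eq:sides} gives $D\le\vartheta+\rho L+o(L)$. Suppose that $x_1=-y$ is the smallest of the $x_j$, so that $\sum_{j\geq2}x_j=y-D$. Using $x^+\geq\beta x$ and $\varphi(x)\geq|x|-\zeta L$, we find
\[
\Phi+s\zeta L\geq\beta\sum_{j\geq2}(2x_j-D)+\sum_{j\geq2}(x_j+y)=(s+2\beta)y-\big(1+\beta(s+1)\big)D .
\]
With \eqref{eq:phi}, this gives $y\le\log\Psi+\theta\vartheta+\theta\rho L+O(\eta)L$. Conclude with \eqref{eq:sides}.
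\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
We have
\[
|m_n(\X,\Theta)-m(\X)|\le|\bar Y_{A_T}-m_{A_T}|+C\max_{j\le s}\ell_j(A_T).
\]
The first term is small enough for both losses, by \eqref{eq:var} and Jensen's inequality. The complement of $\mathcal E\cap\mathcal S$ contributes $O(1/n)$. Part $(i)$ now follows from Lemmas \ref{lem:psi} and \ref{lem:path} with $\theta=1$, since $\eta$ is arbitrary.

For $(ii)$, we use $\theta=1/2$ and the Cauchy--Schwarz inequality:
\[
\big(\E_\Theta[\Psi2^{\vartheta/2}\1_{\mathcal E\cap\mathcal S}]\big)^2\le\E_\Theta[\Psi\1_{\mathcal E\cap\mathcal S}]\;\E_\Theta[\Psi2^{\vartheta}\1_{\mathcal E\cap\mathcal S}] .
\]
By Lemma \ref{lem:psi}, the first factor is at most $n^{O(\eta)}$ for every sample and every $\X$, and the second has mean at most $n^{O(\eta)}$. This proves $(ii)$ for $M=\infty$. A finite forest adds at most $\E[m_n(\X,\Theta)-m(\X)]^2/M=O(1/M)$.
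\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kerf}]
Leaves have $N\le k$, except when a weight exceeds $k$. That event has $\Theta$-probability smaller than any power of $n$. Up to a negligible term, Jensen's inequality thus gives
\[
|\widetilde m_{\infty,n}(\X)-m(\X)|\le k\,\E_\Theta[1/N(A_T)]\;\E_\Theta|m_n(\X,\Theta)-m(\X)| .
\]
Apply Markov's inequality to each factor, using \eqref{eq:var} and Theorem \ref{th:upper}$(i)$ with $M=1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}

Let $\ell=\ell_1(A_n(\X,\Theta))$. We first show that $\ell$ is too large on average, and then that the resulting errors do not cancel between trees.

\begin{lemma}\label{lem:long}
Let $\theta\in\{1,2\}$ and $q-1<\gamma(\theta/(s+2))(d-s+1)$. There is $a>0$, depending only on $s,d,q$, such that $\E\,\ell^\theta\geq n^{-\theta/(s+2)+a}$ for every $\rho$ and $n$ large.
\end{lemma}

\begin{proof}
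Put $\mu=\theta/(s+2)$ and $z=2^{-\mu}$. Call a candidate set \emph{useful} if it meets $\{1,\dots,s\}$. A useful set contains $1$ with probability $p=p_1/(p_1+\dots+p_s)$. By \eqref{eq:pi} and the assumption, $p_{i+1}>zp_i$ for $i<s$. Hence $p<(1-z)/(1-z^s)$.

Let $\mathrm{KL}(f)$ be the Kullback--Leibler divergence, in base $2$, of the Bernoulli law of parameter $f$ from that of parameter $p$. Then
\[
\max_f\big\{\mu(1-fs)-\mathrm{KL}(f)\big\}=\log\frac{1-p+pz^s}{z}>0 .
\]
Let $f$ be the maximizer, so that $0<f<1/s$. For $\tau_0=(s-1)/(s+1-2f)$, a direct computation gives $1-\tau_0>2/(s+2)$ and
\[
\theta\Big((1-f)\tau_0-\frac s{s+2}\Big)-\tau_0\mathrm{KL}(f)=-\frac\theta{s+2}+\tau_0\big(\mu(1-fs)-\mathrm{KL}(f)\big).
\]
We can therefore fix $\tau\in(0,\tau_0)$ and $a>0$ such that
\begin{equation}\label{eq:gain}
\theta\Big((1-f)\tau-\frac s{s+2}\Big)-\tau\,\mathrm{KL}(f)\geq-\frac\theta{s+2}+2a .
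\end{equation}
Leaves grow with $k$, so we may assume that $\kappa<1-\tau$. We work in the setting of Section \ref{sec:branch}, with $\eta$ small.

Let $\Q$ be the law under which a useful set contains $1$ with probability $f$. The probability of being useful and the other conditional laws are unchanged. Signal steps still have probability bounded below, so $\Q[\mathcal S]\to1$ for $C_0$ large. Let $n_0=\lfloor\tau L\rfloor$. With $\Q$-probability tending to one:
\begin{itemize}
\item $fn_0+o(L)$ of the first $n_0$ useful sets contain $1$, so that the likelihood ratio $d\P/d\Q$ up to the $n_0$-th useful set is $n^{-\tau\mathrm{KL}(f)+o(1)}$;
\item $\vartheta=O(\eta)L$, by Lemma \ref{lem:thin};
\item the conclusion of Lemma \ref{lem:balance} holds for all $2\le i,j\le s$.
\end{itemize}
Follow the branch until $n_0$ useful sets have been used or $\sum_{j\geq2}\alpha_j\geq(1-f)n_0$. Until then, $\alpha_1\le fn_0+o(L)$ and $|\alpha|\le n_0+o(L)$. So $\log v\geq(1-\tau-O(\eta))L$, and no leaf is reached.

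Recall that $f<(1-f)/(s-1)$. Up to the first time a relevant coordinate is inactive, we thus have $\alpha_j\le(1-f)n_0/(s-1)+O(\eta)L$ for all $j\le s$. This gives $u_j\geq(1-\tau/\tau_0-O(\eta))L>2\zeta L$, so all relevant coordinates stay active. Each useful set that misses $1$ then increases $\sum_{j\geq2}\alpha_j$ by one.

It follows that, with $\P$-probability at least $n^{-\tau\mathrm{KL}(f)-o(1)}$, the branch reaches an internal node with $\sum_{j\geq2}\alpha_j\geq(1-f)\tau L-o(L)$. The parent $A$ of the leaf then satisfies
\[
\ell_1(A)\geq\frac{|A|}{\ell_2(A)\cdots\ell_s(A)}\geq n^{-\frac s{s+2}+(1-f)\tau-o(1)} .
\]
By \eqref{eq:gain}, $u_1(A)\geq aL$. Lemma \ref{lem:signal} gives $\ell\geq\delta_0\ell_1(A)$, and \eqref{eq:gain} completes the proof.
\end{proof}

We also need a uniform version of the cube-root rate for split points \citep{BY02}.

\begin{lemma}\label{lem:cube}
Let $N(A)>k$ and $u_1(A)\geq cL$. The best cut along coordinate $1$ lies within $L^C(\ell_1(A)/v(A))^{1/3}$ of the middle of the side.
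\end{lemma}

\begin{proof}
Write $v=v(A)$ and $\ell_1=\ell_1(A)$. By symmetry, let the cut be at relative position $1/2+r$ with $r>0$. We may assume that $rv\geq1$. By Lemma \ref{lem:signal} and \eqref{eq:basic}, Lemma \ref{lem:opt} applies with $e=-1$ and $y_0=m_A+r\ell_1/2+O(L^C/\sqrt v)$.

The slab $R$ between the relative positions $1/2+r/2$ and $1/2+r$ has $m_R=m_A+3r\ell_1/4$. Hence
\[
0\geq\sum_{\X_i\in R}w_i(Y_i-y_0)\geq vr^2\ell_1/8-L^C\sqrt{vr}.
\]
So $r\le L^C(v\ell_1^2)^{-1/3}$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Any constant has mean squared distance at least $\ell^2/12$ to $m$ on the leaf. Part $(ii)$ thus follows from Lemma \ref{lem:long} with $\theta=2$.

For $(i)$, take $a$ from Lemma \ref{lem:long} with $\theta=1$. Call a leaf \emph{long} if $\ell\geq n^{-1/(s+2)+a/2}$. All ancestors of a long leaf have $u_1\geq aL-1$. The ratio $\ell_1/v$ is nondecreasing along the branch, and $(\ell_1/v)^{1/3}=\ell_12^{-u_1/3}$. Sum the errors of Lemma \ref{lem:cube} over the $O(L)$ cuts along coordinate $1$, bounding each by the last one. On $\mathcal E$, the first side of a long leaf then has its endpoints within $n^{-a/4}\ell$ of those of a dyadic interval. Let $2^{-I}$ be the length of this interval, where $0\le I\le L$.

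The leaves that are not long contribute $o(\E\ell/L)$ to $\E\ell$, and so does $\mathcal E^c$. Hence there is a deterministic integer $i$ such that
\[
2^{-i}\,\P[\mathcal E,\ \text{the leaf is long},\ I=i]\geq c\,\E\ell/L .
\]
Let $g$ equal $-1$ on the left half and $+1$ on the right half of each dyadic interval of length $2^{-i}$, and let $\Gamma$ be a primitive of $g$. For $x_0<x_1$, put
\[
\psi(x_0,x_1)=\frac1{x_1-x_0}\int_{x_0}^{x_1}\Big(x-\frac{x_0+x_1}2\Big)g(x)\,dx
=\frac{\Gamma(x_0)+\Gamma(x_1)}2-\int_0^1\Gamma\big(x_0+t(x_1-x_0)\big)dt .
\]
We have $|\psi|\le x_1-x_0$, and moving each endpoint by at most $\epsilon$ changes $\psi$ by at most $2\epsilon$. On a dyadic interval, $\psi$ equals $2^{-i}/4$ if the length is at least $2^{-i}$, and zero otherwise. In particular it is never negative there.

On a leaf $A$ with first side $[x_0,x_1]$, the conditional mean of $(m(\X)-m_A)g(X_1)$ is $\psi(x_0,x_1)$, where $X_1$ is the first coordinate of $\X$. With \eqref{eq:var}, we obtain
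\begin{align*}
\E\big[(m(\X)-m_n(\X,\Theta))\,g(X_1)\big]
&\geq\frac{c\,\E\ell}L-2n^{-a/4}\E\ell-n^{-\frac1{s+2}+\frac a2}-\frac{L^C}{\sqrt k}-O(1/n)\\
&\geq n^{-\frac1{s+2}+\frac a2} .
\end{align*}
The left-hand side is unchanged if the tree is replaced by $m_{M,n}$. Since $|g|\le1$, this proves $(i)$, with $a/2$ in place of $a$.
\end{proof}

\end{document}
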